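\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\title{Sharp Asymptotics of the Pickands Constant for Small Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Pickands constant $H_\alpha$ enters the standard tail approximations for maxima of
Gaussian processes, yet its value is known only for $\alpha=1$ and $\alpha=2$. For small
$\alpha$, earlier work places it between $(c_1\alpha)^{1/\alpha}$ and
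$(c_2\alpha)^{1/\alpha}$, with $c_1\approx3.13$ and $c_2\approx51$. This paper determines
$H_\alpha$ up to a bounded factor. As $\alpha\to0$,
\[
H_\alpha\asymp\alpha^{-2/3}\Big(\frac{e^3\alpha}{2}\Big)^{1/\alpha}
\exp\Big\{-a\Big(\frac2\alpha\Big)^{1/3}\Big\},
\]
where $-a=-2.338\ldots$ is the largest zero of the Airy function. The corresponding result
holds for isotropic fields in every dimension. As an application, the expected maximum on
$[0,1]$ of fractional Brownian motion with Hurst index $h\to0$ is shown to be
$\sqrt{2/h}-2^{-1/2}a\,h^{1/6}+O(h^{1/2})$. The proof treats the logarithm of the spatial
scale as time. Self-similarity then reduces both bounds to one time-homogeneous diffusion and
its principal eigenfunction.

\medskip\noindent\emph{Keywords:} Airy function; Extremes of Gaussian fields; Fractional
Brownian motion; Log-correlated fields; Pickands constant.
\end{abstract}

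\section{Introduction}

\subsection{Background}

Maxima of Gaussian processes calibrate simultaneous confidence bands, scan statistics and ruin
probabilities. The basic approximation is due to \citet{Pickands}. Let $\xi$ be a centered
stationary Gaussian process whose covariance is $1-|t|^\alpha+o(|t|^\alpha)$ near zero and is
less than one elsewhere. Then
\[
\Pp\Big(\max_{0\le t\le T}\xi(t)>u\Big)\sim H_\alpha\,T\,u^{2/\alpha}\,\Pp(\xi(0)>u),
\qquad u\to\infty.
\]
To define the constant, let $B$ be fractional Brownian motion on $\R^d$: the continuous
centered Gaussian field with $B(0)=0$ and $\Var\{B(s)-B(t)\}=|s-t|^\alpha$. Set
\begin{equation}\label{eq:def}
H_{\alpha,d}=\lim_{T\to\infty}T^{-d}\,\E\max_{t\in[0,T]^d}
\exp\{\sqrt2B(t)-|t|^\alpha\},\qquad H_\alpha=H_{\alpha,1}.
\end{equation}
The limit exists and is positive and finite for $0<\alpha\le2$; see \citet{Piterbarg}.

The known values are $H_1=1$ and $H_2=\pi^{-1/2}$. Simulation methods are developed in
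\citet{DMR} and \citet{DY}, and an expansion around $\alpha=1$ is given by \citet{DRW}.
Neither approach reaches the limit $\alpha\to0$, which has been studied through inequalities.
\citet{Shao} showed that $H_\alpha^\alpha/\alpha$ lies asymptotically between $1/4$ and about
$51$. The lower bound was improved by \citet{DMR} and \citet{Harper13}. A long-standing
conjecture held that $H_\alpha=1/\Gamma(1/\alpha)$, which would give
$H_\alpha^\alpha/\alpha\to e$. \citet{Harper17} disproved it by showing that
$H_\alpha\ge1.1527^{1/\alpha}/\Gamma(1/\alpha)$ for small $\alpha$. These are the best bounds
known to us, and they differ by a factor exponential in $1/\alpha$.

There is a parallel gap for the expected maximum of $B$ on $[0,1]$. In terms of the Hurst
index $h=\alpha/2$, \citet{BMNZ17,BMNZ18} place it between about $0.2/\sqrt h$ and
$1.695/\sqrt h$ for small $h$.

\subsection{Our study}

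As $\alpha\to0$, suitably normalized fractional Brownian motion approaches a log-correlated
field \citep{NR}; see also \citet{FKS}. This suggests a comparison with branching random
walks. Three difficulties stand in the way of a sharp answer.
\begin{itemize}
\item[1.] The number of scales that contribute to \eqref{eq:def} is of order $1/\alpha$. The
variance per scale changes by a constant factor across them, so the log-correlated limit does
not determine the maximum.
\item[2.] The constant is an exponential moment. It is governed by rare events at coarse
scales and by typical behavior at fine scales, and the two regimes must be matched.
\item[3.] The field has no tree structure, and a fixed loss per scale in any approximation
would change even the exponential rate.
\end{itemize}

We resolve these by indexing the field by the logarithm of the scale and standardizing its
distance to the target level. The result is a diffusion whose coefficients do not depend on
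the scale. Its principal eigenfunction gives a first moment bound and a second moment bound
that agree up to a constant. This determines $H_{\alpha,d}$ up to a bounded factor and closes
both gaps described above.

Several ingredients have a history. The leading order of the maximum of a hierarchical
Gaussian field with varying variance is found in \citet{BK}. For branching processes with
decreasing variance, a cube-root correction was discovered by \citet{FZ}, and its Airy
coefficient was obtained by \citet{NRR}, \citet{Mallein} and \citet{MZ}. Weighting particles
by an eigenfunction of a killed motion goes back to \citet{Kesten}; see also \citet{BBS}. Our
standardization is the classical one for square-root boundaries \citep{Breiman}. We use these
ideas but none of these theorems, and prove the required estimates directly.

Section~\ref{sec:method} sets up the models and states the main theorem.
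Section~\ref{sec:max} treats the expected maximum, and Section~\ref{sec:conc} concludes. The
proofs are collected in the Supplementary Material after the references.

\section{Methodology}\label{sec:method}

\subsection{Notation and a comparison inequality}

Fix the dimension $d$ and put
\[
n=2d/\alpha,\qquad L=n^{1/3},\qquad \sigma(\tau)=\sqrt2\,e^{-\tau/n}\quad(\tau\in\R).
\]
The number $n$ need not be an integer, and it is assumed large throughout. Note that
$\int_\tau^\infty\sigma^2=ne^{-2\tau/n}$. Positive constants $c,C$, and those implicit in
$O(\cdot)$ and $\asymp$, depend only on $d$. We write $-a$ for the largest zero of the Airy
function $\mathrm{Ai}$.

The variogram of a field $X$ is $(s,t)\mapsto\Var\{X(s)-X(t)\}$. For a continuous centered
Gaussian field on a compact set $Q$, let
\[
\W(X;Q)=\E\max_{t\in Q}\exp\{X(t)-\tfrac12\Var X(t)\}.
\]
Thus $H_{\alpha,d}=\lim T^{-d}\W(\sqrt2B;[0,T]^d)$. The following inequality of Slepian type
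is known \citep[see][]{Debicki,Mourtada}. A short proof is included for completeness.

\begin{lemma}\label{lem:comp}
If the variogram of $X$ is at most that of $X'$ on $Q$, then $\W(X;Q)\le\W(X';Q)$. In
particular, $\W$ depends only on the variogram.
\end{lemma}

\subsection{Two multiscale models}\label{sec:models}

\textit{The nested model.} Let $\tau_j=jd\log2$ for $j\ge0$. Attach to each half-open dyadic
subcube of $[0,1)^d$ of side $2^{-j-1}$ an independent Brownian motion on
$[\tau_j,\tau_{j+1}]$. For $t\in[0,1)^d$, concatenate the increments attached to the cubes
containing $t$. This gives a Brownian motion $\beta_\tau(t)$, and we put
$\widetilde X_\tau(t)=\int_0^\tau\sigma(r)\,d\beta_r(t)$.

Let $j$ be the largest integer such that $s\ne t$ lie in one dyadic cube of side $2^{-j}$.
Their paths agree until $\tau_j$ and have independent increments afterwards. Since
$|s-t|\le\sqrt d\,2^{-j}$,
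\begin{equation}\label{eq:tree}
\Var\widetilde X_\infty(t)=n,\qquad
\Var\{\widetilde X_\infty(s)-\widetilde X_\infty(t)\}=2n\,2^{-j\alpha}
\ge2n\big(|s-t|/\sqrt d\big)^\alpha.
\end{equation}

\textit{The stationary model.} The lower bound uses a white noise construction in the manner
of \citet{Takenaka}. Let $\psi$ be the indicator of the centered ball of diameter one,
normalized in $L^2(\R^d)$. Write $\psi*\psi(t)=k(|t|)$, so that $0\le1-k(u)\le Cu$ and
$k(u)=0$ for $u\ge1$. Given white noise $\mathcal N$ on $\R\times\R^d$ and $S\ge0$, define
\[
X_\tau(t)=\int_{-S}^\tau\int_{\R^d}\sigma(r)\,e^{r/2}\,\psi\big(e^{r/d}(t-z)\big)\,
\mathcal N(dr,dz),\qquad -S\le\tau\le\infty.
\]
We take continuous versions, and let $\F_\tau$ be generated by the noise up to time $\tau$.
The model has two useful properties.
\begin{itemize}
\item[(a)] \textbf{Finite range.} For fixed $t$, the process $X_\tau(t)$ has independent
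increments with variance rate $\sigma^2$. After time $\tau=-d\log|s-t|$, the increments at $s$
and at $t$ are independent of each other and of $\F_\tau$.
\item[(b)] \textbf{Power variogram.} With $\rho=|s-t|$, the variogram of $X_\tau$ is
$2\int_{-S}^\tau\sigma(r)^2\{1-k(e^{r/d}\rho)\}\,dr$. The substitution $u=e^{r/d}\rho$ shows
that the same integral over all of $\R$ equals
\begin{equation}\label{eq:vario}
4d\rho^\alpha\int_0^\infty\{1-k(u)\}u^{-1-\alpha}\,du=2n(1+\alpha c_\alpha)\rho^\alpha,
\qquad 0\le c_\alpha\le C.
\end{equation}
The range $r<0$ contributes at most $C\rho\int_{-\infty}^0e^{(1-\alpha)r/d}dr\le C\rho$.
\end{itemize}

\subsection{The gap process}

Fix a point $t$, a target level $x$ and a centering constant $m$. In either model, written
here for $X$, define
\begin{equation}\label{eq:gap}
Y_\tau=e^{\tau/n}\{x-X_\tau(t)\}-m,\qquad\tau\ge0.
\end{equation}
Then $dY=n^{-1}(Y+m)\,d\tau-\sqrt2\,d\beta$ for a Brownian motion $\beta$. Hence $Y$ is a
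time-homogeneous diffusion with generator
\[
\mathcal L=\frac{d^2}{dy^2}+\frac{y+m}{n}\frac{d}{dy}.
\]
At time $\tau$ there are about $e^\tau$ distinguishable points per unit volume. We therefore
choose $m$ so that $\mathcal L$, killed at zero, has principal eigenvalue close to $-1$.

\begin{proposition}\label{prop:eig}
Let $\theta\in\{1,1-1/n\}$. There exist a number
\begin{equation}\label{eq:m}
m=2n-an^{1/3}+O(1)
\end{equation}
and a smooth function $U$ on $[0,\infty)$, positive on $(0,\infty)$, such that $U(0)=0$,
$\mathcal LU=-\theta U$, and
\begin{equation}\label{eq:U}
U(y)\le Cye^{-y}\ \ (y\ge0),\qquad U(y)\ge cye^{-y}\ \ (0\le y\le L),\qquad
\int_0^\infty e^yU(y)\,dy\le CL^2.
\end{equation}
\end{proposition}

The upper bound uses $\theta=1$. The lower bound uses $\theta=1-1/n$. This changes $m$ only by
$O(1)$, but it makes the following second moment finite. We write $\E_y$ for expectation when
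$Y_0=y$.

\begin{proposition}\label{prop:green}
Let $\theta=1-1/n$, and let $\zeta$ be the time at which $Y$ first hits zero. Then
$D_\tau=e^{\theta\tau}U(Y_\tau)\one\{\tau<\zeta\}$ is a martingale, and
\[
\int_0^\infty e^{-\tau}\,\E_yD_\tau^2\,d\tau\le CU(y),\qquad0<y\le L.
\]
\end{proposition}

\subsection{Asymptotics of the constant}

\begin{theorem}\label{thm:main}
For every $d\ge1$ there are positive constants $c$, $C$ and $\alpha_0$ such that, for
$0<\alpha\le\alpha_0$ and $n=2d/\alpha$,
\[
c\;\le\;\frac{H_{\alpha,d}}{n^{2/3}\,(e^3/n)^{n/2}\,\exp(-an^{1/3})}\;\le\;C.
\]
\end{theorem}

Each factor has a simple origin. Rescaling space so that the variogram becomes
$2n|s-t|^\alpha$ produces $n^{-n/2}$. The variance of the scales $\tau\ge0$ produces
$e^{-n/2}$, and their typical maximum produces $e^m$. Finally, an excess $y\le L$ over $m$ has
probability of order $ye^{-y}$, which contributes $L^2=n^{2/3}$ to the exponential moment.

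Taking $d=1$ and applying Stirling's formula gives the exact exponential rate.

\begin{corollary}
As $\alpha\to0$,
\[
H_\alpha^\alpha/\alpha\to e^3/2=10.04\ldots,\qquad
\{\Gamma(1/\alpha)H_\alpha\}^\alpha\to e^2/2=3.69\ldots.
\]
\end{corollary}

Thus the number $1.1527$ in the bound of \citet{Harper17} can be replaced by any number below
$e^2/2$, and by none above it.

\section{Application to the Expected Maximum}\label{sec:max}

The same estimates locate the maximum of the field itself.

\begin{theorem}\label{thm:max}
For every $d\ge1$, as $n=2d/\alpha\to\infty$,
\[
\E\max_{t\in[0,1]^d}B(t)=\sqrt{2n}-\frac{a}{\sqrt2}\,n^{-1/6}+O(n^{-1/2}).
\]
\end{theorem}

For $d=1$ we have $n=1/h$. The constant bracketed by \citet{BMNZ17,BMNZ18} is therefore
$\sqrt2$. The proof adds one ingredient, the tightness argument of \citet{DH}, in the form
used for Gaussian fields by \citet{BDZ}.

\section{Conclusion}\label{sec:conc}

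We have found the small-exponent behavior of the Pickands constant in every dimension,
including the exponential rate, the Airy correction and the power of $\alpha$. The argument
also gives a two-term expansion of the expected maximum of fractional Brownian motion.

We have not shown that the ratio in Theorem~\ref{thm:main} converges. We expect that it does,
with a limit involving the tail constant of the maximum of a log-correlated field. Our
constants $c$ and $C$ are not optimized, so the theorem does not replace simulation at moderate
$\alpha$. It would also be of interest to treat fields with a different exponent in each
coordinate.

\begin{thebibliography}{99}\small
\bibitem[Berestycki et al.(2013)]{BBS} Berestycki, J., Berestycki, N. and Schweinsberg, J.
(2013). The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.}
\textbf{41}.
\bibitem[Bolthausen et al.(2011)]{BDZ} Bolthausen, E., Deuschel, J.-D. and Zeitouni, O.
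(2011). Recursions and tightness for the maximum of the discrete, two dimensional Gaussian
free field. \emph{Electron. Commun. Probab.} \textbf{16}.
\bibitem[Borovkov et al.(2017)]{BMNZ17} Borovkov, K., Mishura, Y., Novikov, A. and
Zhitlukhin, M. (2017). Bounds for expected maxima of Gaussian processes and their discrete
approximations. \emph{Stochastics} \textbf{89}.
\bibitem[Borovkov et al.(2018)]{BMNZ18} Borovkov, K., Mishura, Y., Novikov, A. and
Zhitlukhin, M. (2018). New and refined bounds for expected maxima of fractional Brownian
motion. \emph{Statist. Probab. Lett.} \textbf{137}.
\bibitem[Bovier and Kurkova(2004)]{BK} Bovier, A. and Kurkova, I. (2004). Derrida's
generalized random energy models 2: models with continuous hierarchies. \emph{Ann. Inst. H.
Poincar\'e Probab. Statist.} \textbf{40}.
\bibitem[Breiman(1967)]{Breiman} Breiman, L. (1967). First exit times from a square root
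boundary. \emph{Proc. Fifth Berkeley Symp. Math. Statist. Probab.} \textbf{2}.
\bibitem[D\k{e}bicki(2002)]{Debicki} D\k{e}bicki, K. (2002). Ruin probability for Gaussian
integrated processes. \emph{Stochastic Process. Appl.} \textbf{98}.
\bibitem[D\k{e}bicki et al.(2003)]{DMR} D\k{e}bicki, K., Michna, Z. and Rolski, T. (2003).
Simulation of the asymptotic constant in some fluid models. \emph{Stoch. Models} \textbf{19}.
\bibitem[Dekking and Host(1991)]{DH} Dekking, F. M. and Host, B. (1991). Limit distributions
for minimal displacement of branching random walks. \emph{Probab. Theory Related Fields}
\textbf{90}.
\bibitem[Delorme et al.(2017)]{DRW} Delorme, M., Rosso, A. and Wiese, K. J. (2017). Pickands'
constant at first order in an expansion around Brownian motion. \emph{J. Phys. A} \textbf{50}.
\bibitem[Dieker and Yakir(2014)]{DY} Dieker, A. B. and Yakir, B. (2014). On asymptotic
constants in the theory of extremes for Gaussian processes. \emph{Bernoulli} \textbf{20}.
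\bibitem[Fang and Zeitouni(2012)]{FZ} Fang, M. and Zeitouni, O. (2012). Slowdown for time
inhomogeneous branching Brownian motion. \emph{J. Stat. Phys.} \textbf{149}.
\bibitem[Fyodorov et al.(2016)]{FKS} Fyodorov, Y. V., Khoruzhenko, B. A. and Simm, N. J.
(2016). Fractional Brownian motion with Hurst index $H=0$ and the Gaussian unitary ensemble.
\emph{Ann. Probab.} \textbf{44}.
\bibitem[Harper(2013)]{Harper13} Harper, A. J. (2013). Bounds on the suprema of Gaussian
processes, and omega results for the sum of a random multiplicative function. \emph{Ann. Appl.
Probab.} \textbf{23}.
\bibitem[Harper(2017)]{Harper17} Harper, A. J. (2017). Pickands' constant $H_\alpha$ does not
equal $1/\Gamma(1/\alpha)$, for small $\alpha$. \emph{Bernoulli} \textbf{23}.
\bibitem[Kesten(1978)]{Kesten} Kesten, H. (1978). Branching Brownian motion with absorption.
\emph{Stochastic Process. Appl.} \textbf{7}.
\bibitem[Maillard and Zeitouni(2016)]{MZ} Maillard, P. and Zeitouni, O. (2016). Slowdown in
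branching Brownian motion with inhomogeneous variance. \emph{Ann. Inst. H. Poincar\'e Probab.
Statist.} \textbf{52}.
\bibitem[Mallein(2015)]{Mallein} Mallein, B. (2015). Maximal displacement of a branching
random walk in time-inhomogeneous environment. \emph{Stochastic Process. Appl.} \textbf{125}.
\bibitem[Mourtada(2023)]{Mourtada} Mourtada, J. (2023). Universal coding, intrinsic volumes,
and metric complexity. arXiv preprint.
\bibitem[Neuman and Rosenbaum(2018)]{NR} Neuman, E. and Rosenbaum, M. (2018). Fractional
Brownian motion with zero Hurst parameter: a rough volatility viewpoint. \emph{Electron.
Commun. Probab.} \textbf{23}.
\bibitem[Nolen et al.(2015)]{NRR} Nolen, J., Roquejoffre, J.-M. and Ryzhik, L. (2015).
Power-like delay in time inhomogeneous Fisher--KPP equations. \emph{Comm. Partial Differential
Equations} \textbf{40}.
\bibitem[Pickands(1969)]{Pickands} Pickands, J. (1969). Upcrossing probabilities for
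stationary Gaussian processes. \emph{Trans. Amer. Math. Soc.} \textbf{145}.
\bibitem[Piterbarg(1996)]{Piterbarg} Piterbarg, V. I. (1996). \emph{Asymptotic Methods in the
Theory of Gaussian Processes and Fields}. American Mathematical Society.
\bibitem[Shao(1996)]{Shao} Shao, Q.-M. (1996). Bounds and estimators of a basic constant in
extreme value theory of Gaussian processes. \emph{Statist. Sinica} \textbf{6}.
\bibitem[Takenaka(1991)]{Takenaka} Takenaka, S. (1991). Integral-geometric construction of
self-similar stable processes. \emph{Nagoya Math. J.} \textbf{123}.
\end{thebibliography}

\renewcommand{\thesection}{S}
\section{Supplementary Material}

We prove the auxiliary results first, then the two halves of Theorem~\ref{thm:main}, and
finally Theorem~\ref{thm:max}.

\subsection{Auxiliary results}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
By monotone convergence we may assume that $Q$ is finite. For $b>1$ let
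$\Phi(x)=(\sum_te^{bx_t})^{1/b}$. Then $\partial_s\partial_t\Phi\le0$ for $s\ne t$. Also
$\sum_t\partial_t\Phi=\Phi$, so that $\sum_t\partial_s\partial_t\Phi=\partial_s\Phi$.

Let $R$ be the covariance matrix of $X'$ minus that of $X$. Interpolate linearly between the
two covariances, always taking the mean to be minus half the variance. By Gaussian integration
by parts, the derivative of $\E\Phi$ along this path is
\[
\frac12\sum_{s,t}R_{st}\,\E\,\partial_s\partial_t\Phi-\frac12\sum_sR_{ss}\,\E\,\partial_s\Phi
=-\frac14\sum_{s\ne t}(R_{ss}+R_{tt}-2R_{st})\,\E\,\partial_s\partial_t\Phi\ge0.
\]
Letting $b\to\infty$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eig}]
Put $p(y)=(2my+y^2)/(2n)$ and $U=e^{-p/2}f$. Since $\mathcal L=\partial^2+p'\partial$,
\[
\mathcal LU=e^{-p/2}\Big[f''-\Big\{\frac{(m+y)^2}{4n^2}+\frac1{2n}\Big\}f\Big].
\]
For $m\in[n,2n]$ let $\gamma=m/(2n^2)$. Let $\Lambda(m)$ be the lowest Dirichlet eigenvalue of
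$-\partial^2+\gamma y+y^2/(4n^2)$ on $(0,\infty)$. Take $f$ to be its positive eigenfunction,
normalized by $f'(0)=1$. Then $\mathcal LU=-\theta U$ holds provided that
\begin{equation}\label{eq:choose}
\frac{m^2}{4n^2}+\frac1{2n}+\Lambda(m)=\theta.
\end{equation}

The operator $-\partial^2+\gamma y$ has lowest Dirichlet eigenvalue $a\gamma^{2/3}$, with
eigenfunction $\mathrm{Ai}(\gamma^{1/3}y-a)$. Dropping the quadratic term gives a lower bound
on $\Lambda$, and using this eigenfunction as a trial function gives an upper bound:
\[
a\gamma^{2/3}\le\Lambda(m)\le a\gamma^{2/3}+Cn^{-4/3}.
\]
As an infimum of affine functions of $m>0$, the function $\Lambda$ is concave and hence
continuous. The left side of \eqref{eq:choose} is $1/4+o(1)$ at $m=n$ and exceeds one at
$m=2n$. So \eqref{eq:choose} has a solution in $[n,2n]$. For this solution
$m/(2n)=1-O(n^{-2/3})$, and therefore $\Lambda=an^{-2/3}+O(n^{-4/3})$. Substituting back gives
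$m^2/(4n^2)=1-an^{-2/3}+O(1/n)$, which is \eqref{eq:m}.

Next we bound $f$. It satisfies $f''=qf$, where $q(y)=\gamma y+y^2/(4n^2)-\Lambda$ is
increasing. Thus $f$ is concave up to the zero of $q$. Beyond that point it is positive,
convex and square integrable, so it decreases to zero. Hence $f(y)\le y$ everywhere. It
follows that $f''\ge-\Lambda y$ and $f(y)\ge y-\Lambda y^3/6$. Since $\Lambda L^2\to a<3$,
\begin{equation}\label{eq:f}
f(y)\le y\quad(y\ge0),\qquad f(y)\ge y/2\quad(0\le y\le L).
\end{equation}
Let $y_1=2\Lambda/\gamma=O(L)$. For $y\ge y_1$ we have $q\ge\Lambda$, and the maximum principle
gives $f(y)\le f(y_1)\exp\{-\sqrt\Lambda(y-y_1)\}$. Consequently
$\int_0^\infty f\le y_1^2/2+y_1/\sqrt\Lambda\le CL^2$.

Finally let $\delta=1-m/(2n)$, so that $0\le\delta\le Cn^{-2/3}$. Then
$y-p(y)/2=\delta y-y^2/(4n)$. This is at most $n\delta^2\le C$ for all $y$, and at least $-1$
on $[0,L]$. Therefore $e^yU\le Cf$ everywhere and $e^yU\ge cf$ on $[0,L]$. The bounds
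\eqref{eq:U} follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Since $U$ is bounded, $U(0)=0$ and $\mathcal LU=-\theta U$, It\^o's formula shows that $D$ is
a martingale. As $2\theta-1=\theta-1/n$, the integral to be bounded is
\begin{equation}\label{eq:res}
\E_y\int_0^\zeta e^{(\theta-1/n)\tau}U(Y_\tau)^2\,d\tau.
\end{equation}
Suppose that $G\ge0$ is $C^1$ and piecewise $C^2$ on $(0,\infty)$, and that
$-(\mathcal L+\theta-1/n)G\ge U^2$. Apply It\^o's formula to $e^{(\theta-1/n)\tau}G(Y_\tau)$,
stopped at a finite time or on leaving a compact subset of $(0,\infty)$. Monotone convergence
then shows that \eqref{eq:res} is at most $G(y)$.

We look for $G=Ug$. With $f$ as in the preceding proof,
$(\mathcal L+\theta)(Ug)=Uf^{-2}(f^2g')'$. It therefore suffices to find $g\ge0$, bounded by
$C$ on $(0,L]$, such that
\begin{equation}\label{eq:g}
-(f^2g')'+f^2g/n\ge w,\qquad w:=f^2U\le Cy^3e^{-y}.
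\end{equation}
Let $\kappa=\int_0^\infty w\big/\int_0^Lf^2$. By \eqref{eq:f}, $\kappa\le C/L^3=C/n$. Define
$\varphi$ by $\varphi(0)=0$ and
\[
f(y)^2\varphi'(y)=-\int_0^y\big(w-\kappa f^2\one_{[0,L]}\big).
\]
On $(0,L]$, \eqref{eq:f} gives $|\varphi'(y)|\le C\min(y^2,y^{-2})+C\kappa y$, so
$|\varphi|\le C$ there. For $y\ge L$ we have $f^2\varphi'=\int_y^\infty w\ge0$. Hence
$g=\varphi+\sup_{[0,L]}|\varphi|+n\kappa$ is at least $n\kappa$ everywhere and at most $C$ on
$(0,L]$. Moreover
\[
-(f^2g')'+f^2g/n=w-\kappa f^2\one_{[0,L]}+f^2g/n\ge w,
\]
which is \eqref{eq:g}.
\end{proof}

\subsection{The upper bound in Theorem~\ref{thm:main}}

Take $m$ and $U$ from Proposition~\ref{prop:eig} with $\theta=1$. Let $\widetilde M$ be the
maximum of $\widetilde X_\infty$ over a finite subset of $[0,1)^d$. Fix $y>1$ and $x=m+y$, so
that each gap process \eqref{eq:gap} starts at $y$. Let $\vartheta(t)$ be the time at which
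the gap process at $t$ first hits one, and write $\vartheta$ for a variable with this law.

The process $e^\tau U(Y_\tau)$, stopped at $\vartheta$, is a nonnegative martingale. Hence
$\E(e^\vartheta;\vartheta<\infty)\le U(y)/U(1)$. If $\widetilde X_\infty(t)>x$, then the gap
process at $t$ is eventually negative, so $\vartheta(t)<\infty$. Up to time $\tau_{j+1}$ there
are at most $2^{d(j+1)}=2^de^{\tau_j}$ distinct paths. A union bound gives
\begin{equation}\label{eq:tail}
\Pp(\widetilde M>m+y)\le\sum_{j\ge0}2^de^{\tau_j}\,\Pp(\tau_j<\vartheta\le\tau_{j+1})
\le2^d\,\frac{U(y)}{U(1)}\le CU(y).
\end{equation}
By \eqref{eq:U},
\[
\E e^{\widetilde M}=\int_\R e^x\,\Pp(\widetilde M>x)\,dx
\le e^{m+1}+Ce^m\int_1^\infty e^yU(y)\,dy\le CL^2e^m.
\]

Put $\ell_0=n^{1/\alpha}/\sqrt d$. The field $t\mapsto\sqrt2B(\ell_0t)$ has variogram
$2n(|s-t|/\sqrt d)^\alpha$. Apply \eqref{eq:tree} and Lemma~\ref{lem:comp} on finite sets that
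increase to a dense subset of the unit cube. This yields
\[
\W(\sqrt2B;[0,\ell_0]^d)\le CL^2e^{m-n/2}.
\]
The functional $\W(\sqrt2B;\cdot)$ is subadditive, and it is translation invariant by
Lemma~\ref{lem:comp}. Tiling large cubes by cubes of side $\ell_0$, we obtain
\[
H_{\alpha,d}\le\ell_0^{-d}\,\W(\sqrt2B;[0,\ell_0]^d)\le Cn^{-n/2}L^2e^{m-n/2}.
\]
By \eqref{eq:m}, this is the stated upper bound.\qed

\subsection{The lower bound in Theorem~\ref{thm:main}}\label{sec:lower}

Now take $m$ and $U$ with $\theta=1-1/n$, and use the stationary model. Let $Q$ be a cube of
diameter $e^{S/d}$, and put
\[
V=\int_{-S}^0\sigma^2,\qquad K=L^2e^{m+V/2}.
\]
We shall show that, for all $N$ larger than some $N_0(n)$ and uniformly in $S$,
\begin{equation}\label{eq:goal}
\E\exp\Big\{\max_{t\in Q}X_N(t)\Big\}\ge c\,|Q|\,K.
\end{equation}

\textit{Step 1: a second moment inequality.} Let $A(t)\ge0$ be a fixed bounded measurable
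functional of the path $(X_\tau(t))_{-S\le\tau\le N}$. Write
$A_\tau(t)=\E\{A(t)\mid\F_\tau\}$, whose law does not depend on $t$. For distinct $s,t\in Q$
the time $\tau=-d\log|s-t|$ is at least $-S$. Property (a) of Section~\ref{sec:models} and the
Cauchy--Schwarz inequality give
\[
\E A(s)A(t)=\E A_\tau(s)A_\tau(t)\le\E A_\tau^2.
\]
A ball of radius $e^{-\tau/d}$ has volume proportional to $e^{-\tau}$. Integrating over $s$
and $t$,
\begin{equation}\label{eq:second}
\E\Big\{\int_QA(t)\,dt\Big\}^2\le C|Q|\int_{-S}^\infty e^{-\tau}\,\E A_\tau^2\,d\tau.
\end{equation}

\textit{Step 2: the weights.} For $r\ge0$ let
\[
\Delta(r)=\int_0^r(e^{2u/n}-1)\,du\ge\frac{r^2}{n},\qquad
v(r)=\int_{-r}^0\sigma^2=2r+2\Delta(r).
\]
Fix $x\in\R$ and $t\in Q$, and suppress $t$ from the notation. Extend the gap process
\eqref{eq:gap} to negative times by
\begin{equation}\label{eq:back}
Y_{-r}=x-X_{-r}-m-2r-\Delta(r)=Y_0+(X_0-X_{-r})-2r-\Delta(r).
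\end{equation}
Define the event
\[
E_x=\big\{L/2\le Y_0\le L,\ \ Y_{-r}\ge L/4+\Delta(r)/2\text{ for all }0\le r\le S\big\}.
\]
Let $A^x=\one_{E_x}D_N$, with $D$ as in Proposition~\ref{prop:green}, and let
$I_x=\int_QA^x(t)\,dt$. We compute moments under the measure $e^x\,dx\otimes\Pp$.

\textit{Step 3: the first moment.} Change variables from $x$ to $y=Y_0=x-X_0-m$, and tilt
$\Pp$ by the density $e^{X_0-V/2}$. Under the tilted law, $X_0-X_{-r}=\beta_{v(r)}+v(r)$ for a
standard Brownian motion $\beta$. Thus \eqref{eq:back} becomes
$Y_{-r}=y+\beta_{v(r)}+\Delta(r)$. For every measurable $\phi\ge0$ we obtain
\begin{equation}\label{eq:tilt}
\int_\R e^x\,\E\{\one_{E_x}\phi(Y_0)\}\,dx=e^{m+V/2}\int_{L/2}^Le^y\phi(y)\,\pi(y)\,dy,
\end{equation}
where $\pi(y)=\Pp\{\beta_{v(r)}\ge L/4-y-\Delta(r)/2\text{ for all }0\le r\le S\}$.

We claim that $\pi(y)\ge c$ for $y\ge L/2$. Since $n=L^3$,
\[
2r\le2\sqrt{n\Delta}=2L\sqrt{L\Delta}\le L(L+\Delta),
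\]
so $v\le2L(L+\Delta)$. Hence $L/4+\Delta/2\ge L/8+v/(16L)$. The formula for Brownian motion
staying above a line gives
\[
\pi(y)\ge\Pp\Big(\beta_u\ge-\frac L8-\frac u{16L}\text{ for all }u\ge0\Big)=1-e^{-1/64}.
\]
Because $D$ is a martingale, $A_0^x=\one_{E_x}U(Y_0)$. By \eqref{eq:U} and \eqref{eq:tilt},
\begin{equation}\label{eq:first}
\int_\R e^x\,\E A^x\,dx\asymp K.
\end{equation}

\textit{Step 4: the second moment.} For $\tau\ge0$ we have
$A^x_\tau=\one_{E_x}D_{\tau\wedge N}$. Since $D^2$ is a submartingale and $Y_0\le L$ on $E_x$,
Proposition~\ref{prop:green} gives
\[
\int_0^\infty e^{-\tau}\,\E(A^x_\tau)^2\,d\tau\le C\,\E\{\one_{E_x}U(Y_0)\}=C\,\E A^x.
\]
For $\tau=-r\le0$, equation \eqref{eq:back} yields
\[
\E(e^{-Y_0}\mid\F_{-r})=\exp\{-Y_{-r}+v(r)/2-2r-\Delta(r)\}=e^{-Y_{-r}-r}.
\]
On $E_x$ we have $U(Y_0)\le CLe^{-Y_0}$ and $Y_{-r}\ge L/4+r^2/(2n)$. The second condition is
$\F_{-r}$-measurable. Therefore
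\[
A^x_{-r}\le CL\exp\{-r-L/4-r^2/(2n)\}.
\]
Applying this bound to one factor of $(A^x_{-r})^2$,
\[
\int_0^Se^{r}\,\E(A^x_{-r})^2\,dr\le CL\sqrt n\,e^{-L/4}\,\E A^x\le C\,\E A^x.
\]
Together with \eqref{eq:second} and \eqref{eq:first}, these estimates show that
\begin{equation}\label{eq:sec}
\int_\R e^x\,\E I_x^2\,dx\le C|Q|K.
\end{equation}

\textit{Step 5: reaching the level.} Let
$I'_x=\int_QA^x(t)\one\{Y_N(t)\le2N\}\,dt\le I_x$. By \eqref{eq:U},
\begin{equation}\label{eq:cut}
D_N\one\{Y_N>2N\}\le CNe^{-N}.
\end{equation}
By \eqref{eq:tilt} with $\phi=1$, the truncation lowers the left side of \eqref{eq:first} by
at most $CNe^{-N}e^LK$. Hence $\int e^x\,\E I'_x\,dx\ge c|Q|K$ once $N\ge N_0(n)$.

Enlarge $N_0(n)$ so that $(2N+m)e^{-N/n}\le1$ for $N\ge N_0(n)$. By \eqref{eq:gap}, $I'_x>0$
then implies $\max_QX_N\ge x-1$. The Cauchy--Schwarz inequality and \eqref{eq:sec} give
\[
e\,\E\exp\Big\{\max_QX_N\Big\}\ge\int_\R e^x\,\Pp(I'_x>0)\,dx
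\ge\frac{\big(\int e^x\,\E I'_x\,dx\big)^2}{\int e^x\,\E I_x^2\,dx}\ge c|Q|K.
\]
This proves \eqref{eq:goal}.

\textit{Step 6: return to fractional Brownian motion.} Define $\ell$ by
$\ell^\alpha=n(1+\alpha c_\alpha)$, so that $\ell^d\le Cn^{n/2}$. By \eqref{eq:vario}, the
variogram of $X_N$ is at most that of $t\mapsto\sqrt2B(\ell t)$. Also $\Var X_N(t)\le V+n$.
Lemma~\ref{lem:comp} and \eqref{eq:goal} give
\[
\W(\sqrt2B;\ell Q)\ge\W(X_N;Q)\ge c\,e^{-(V+n)/2}|Q|K=c\,|Q|L^2e^{m-n/2}.
\]
Divide by $|\ell Q|=\ell^d|Q|$ and let $S\to\infty$. We obtain
$H_{\alpha,d}\ge cn^{-n/2}L^2e^{m-n/2}$, and \eqref{eq:m} completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:max}}

Let $\mu=\E\max_{[0,1]^d}\sqrt{2n}\,B$ and $m_*=2n-an^{1/3}$. We must show that
$\mu=m_*+O(1)$. We use the Sudakov--Fernique inequality: the expected maximum of a centered
Gaussian field is nondecreasing in its variogram.

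By \eqref{eq:tail} and \eqref{eq:U}, $\E\widetilde M\le m_*+C$. Then \eqref{eq:tree} gives
$d^{-\alpha/4}\mu\le m_*+C$. Since $d^{\alpha/4}=1+O(1/n)$, it follows that $\mu\le m_*+C$. In
particular $\mu=O(n)$. Hence $\mu$ changes by only $O(1)$ if the variogram is multiplied by
$1+O(\alpha)$. By self-similarity, the same is true if the unit cube is replaced by a cube of
side $\asymp1$.

For the lower bound take the stationary model with $S=0$, a cube $Q$ of diameter one, and
$\theta=1-1/n$. Put $x=m+2$ and $A=D_N$, so that $Y_0=2$ and $\E A=U(2)\ge c$. By
\eqref{eq:second} and Proposition~\ref{prop:green}, $\E(\int_QA)^2\le C$. Truncating by
\eqref{eq:cut} and applying the Cauchy--Schwarz inequality as in Step 5 gives
$\Pp(\max_QX_N\ge m)\ge c$ for large $N$. The field $X_\infty-X_N$ is symmetric and
independent of $\F_N$. Evaluating it at an $\F_N$-measurable maximizer of $X_N$ shows that
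$M=\max_QX_\infty$ satisfies
\begin{equation}\label{eq:pos}
\Pp(M\ge m)\ge c.
\end{equation}

Let $M'$ be the maximum of $X_\infty$ over a translate of $Q$ at distance one from $Q$. Then
$M'$ is an independent copy of $M$. By property (b) of Section~\ref{sec:models}, the variogram
of $X_\infty$ at distance $\rho$ lies between $2n\rho^\alpha-C\rho$ and
$2n(1+C\alpha)\rho^\alpha$. The upper estimate gives
\[
\E\max(M,M')\le\mu+C.
\]
The lower estimate shows that the variogram of $\sqrt{2n}\,B$ is at most that of $X_\infty$
plus an independent field with variogram $C\rho$. The latter field has expected maximum $O(1)$
on $Q$, so $\mu\le\E M+C$. Combining these two inequalities with \eqref{eq:pos},
\[
c\,\E(m-M)_+\le\E(M'-M)_+=\E\max(M,M')-\E M\le C.
\]
Thus $\mu\ge\E M-C\ge m-C\ge m_*-C$. Dividing $\mu=m_*+O(1)$ by $\sqrt{2n}$ proves the
theorem.\qed

\end{document}
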